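\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{hypothesis}{Hypothesis}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title{Almost-Polynomial Worst-Case Hardness of Certifying\\ the Restricted Isometry Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The restricted isometry property (RIP) guarantees that a sensing matrix allows the recovery of sparse signals. Its certification was known to be hard with an arbitrarily large gap under average-case assumptions and under the Small-Set Expansion Hypothesis. From satisfiability, only a small constant gap in the RIP parameter was known. We give a deterministic reduction from 3SAT with an almost-polynomial gap in both the order and the parameter. Let $N$ be the number of columns and $R=2^{(\log N)^{1-\epsilon}}$. Under the Satisfiability Hypothesis (also called Almost-ETH), no polynomial-time algorithm can distinguish matrices that satisfy the RIP of order $Rk$ with parameter $1/R$ from matrices that shrink the squared norm of some $k$-sparse vector by a factor $R$. Every constant gap is already hard if 3SAT on $m$ clauses requires time $2^{m^{\gamma}}$ for some $\gamma>1/2$.

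The same reduction gives almost-polynomial hardness for the $2\to4$ norm. For the lower inequality of the RIP alone, with normalized columns, we obtain the same gap assuming only that NP has no randomized quasi-polynomial time algorithms.
\end{abstract}

\section{Introduction}

Let $\Phi$ be a real $n\times N$ matrix, and call a vector $k$-sparse if at most $k$ of its coordinates are nonzero. The matrix satisfies the Restricted Isometry Property of order $k$ with parameter $\delta$, or $(k,\delta)$-RIP, if
\[
(1-\delta)\norm{x}^2\le\norm{\Phi x}^2\le(1+\delta)\norm{x}^2
\]
for all $k$-sparse $x$. Norms are Euclidean unless indicated otherwise. The $(2k,\delta)$-RIP with $\delta<\sqrt2-1$ allows the recovery of $k$-sparse signals by linear programming~\cite{Candes}. Random matrices have the property with nearly optimal parameters, so one would like to be able to check it on a given matrix. Even a very crude check would be useful. The following definition measures the crudeness by one number.

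\begin{definition}\label{def:gap}
Let $R\ge3$. A pair $(\Phi,k)$ is \emph{$R$-good} if $\Phi$ satisfies the $(Rk,1/R)$-RIP. It is \emph{$R$-bad} if $\norm{\Phi x}^2\le\norm{x}^2/R$ for some nonzero $k$-sparse $x$. The \emph{$R$-gap problem} is to distinguish these two cases, given a rational matrix $\Phi$ and an integer $k$.
\end{definition}

In the bad case the $(k,\delta)$-RIP fails for every $\delta<1-1/R$.

The first hardness results are due to Koiran and Zouzias~\cite{KZ11}, who made two average-case hypotheses on dense subgraphs. Under the first, the RIP parameter cannot be approximated within any constant factor, on instances where it tends to $0$. Under the second, an arbitrarily small constant parameter cannot be told from $\kappa/2$, for an unspecified constant $\kappa<1$. Later average-case results rely on planted cliques and planted dense subgraphs~\cite{KZ14,WBP16}, or concern low-degree algorithms~\cite{DKWB21}. Wang, Berthet and Plan~\cite{WBP16} reach polynomial gaps in this way.

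Less is known in the worst case. Exact certification is NP-hard~\cite{BDMS13,TP14}. Natarajan and Wu~\cite{NW14} proved hardness for every constant gap under the Small-Set Expansion Hypothesis, and asked for a reduction from a canonical problem. Weed~\cite{Weed18} proved that it is NP-hard to distinguish the $(k,\delta)$-RIP from the failure of the $(k/\lambda_1,\lambda_2\delta)$-RIP, for certain constants $\lambda_1,\lambda_2$ slightly above $1$. Two recent results concern the kernel of $\Phi$. Hair and Sahai~\cite{HS26} show that the sparsest kernel vector is NP-hard to approximate within $N^{1-\epsilon}$. Bhattiprolu~\cite{Bha26} shows almost-polynomial hardness for the $\ell_1$--$\ell_2$ distortion of a subspace. Neither statement provides a near-isometry on sparse vectors in the good case.

\subsection*{Hardness Results}

We obtain large gaps from the worst-case hardness of 3SAT. Suppose that formulas with $m$ clauses cannot be decided in time $2^{O(m^\gamma)}$, for some $\gamma\in(1/2,1)$. Theorem~\ref{thm:main} shows that the $R$-gap problem has no polynomial-time algorithm for
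\[
R=2^{(\log N)^\beta},\qquad\text{for every }0<\beta<2-1/\gamma .
\]
It also gives a quasi-polynomial time lower bound for every constant $R$, with $k=\Omega(N)$. The Satisfiability Hypothesis allows every $\gamma<1$, and hence every $\beta<1$. Theorem~\ref{thm:rect} extends this to matrices with many more columns than rows.

These conclusions are stronger than the gaps of~\cite{KZ11,NW14,Weed18}. The RIP parameter tends to $0$ in one case and is at least $1-o(1)$ in the other, while the ratio of the two orders is almost polynomial. To our knowledge, no arbitrarily large gap in the RIP parameter had been derived from the hardness of satisfiability.

Our assumption is stronger than $\mathsf P\ne\mathsf{NP}$, and the NP-hardness of the gap problem remains open. We know of no implication between our assumption and those of~\cite{KZ11,NW14,WBP16}. If only the lower inequality of the RIP is to be certified, the assumption can be weakened to the absence of randomized quasi-polynomial time algorithms for NP. This is Theorem~\ref{thm:lower}, which we prove by a reduction from Bhattiprolu's theorem.

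\subsection*{Methods}

We encode an assignment as a unit vector $y$, and we define a subspace of symmetric tensors which contains $y^{\otimes w}$ whenever the assignment is satisfying. If the formula is far from satisfiable, we show that every tensor in the subspace is entangled across a cut that separates a short block of positions from the others. We then apply a Gaussian-like isometry to each block. An unentangled block produces larger fluctuations than an entangled one. Over $t$ blocks, this difference grows into a factor $e^{\Omega(t)}$ in sparsity.

Several ingredients come from the study of unentangled quantum proofs. Checking a formula through birthday collisions among copies of $y$ is due to Aaronson et al.~\cite{ABDFS09}, and our linear constraints are modeled on the tests of Chen and Drucker~\cite{CD10}. We use the product test of Harrow and Montanaro~\cite{HM13}, with an induction due to Soleimanifar and Wright~\cite{SW22}. Manurangsi~\cite{Man17} used birthday collisions to get almost-polynomial gaps for dense subgraphs.

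The closest reduction is that of Barak et al.~\cite{BBHKSZ12}, who used Gaussian-like vectors to pass from entanglement to the $2\to4$ norm. It gives factors up to $2^{(\log N)^{1/2-\epsilon}}$; see also~\cite{HT26}. A large $2\to4$ norm does not suffice here, since it may be caused by a vector with only a tiny part of its mass on a small set. The main new step is Proposition~\ref{prop:depletion}, an entanglement bound which grows linearly with the number of copies and survives conditioning. It lets all blocks share the same copies. As a by-product, it raises the exponent for the $2\to4$ norm from $1/2-\epsilon$ to $1-\epsilon$ (Corollary~\ref{cor:24}).

\subsection*{Organization of the paper}

Section~\ref{sec:forms} collects the probabilistic estimates, with one proof deferred to the appendix. Section~\ref{sec:sat} states the hypothesis on satisfiability, and Section~\ref{sec:tensors} studies the subspace of tensors. We treat square matrices in Section~\ref{sec:square} and rectangular ones in Section~\ref{sec:rect}. Section~\ref{sec:lower}, on the lower inequality, is independent of the rest and ends with a table of the results.

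\section{Quadratic Forms of Random Vectors}\label{sec:forms}

A \emph{density matrix} is a real symmetric positive semi-definite matrix $\rho$ of trace $1$. In this section we show that a fractional moment of a random quadratic form separates the case $\tr\rho^2=1$ (rank one) from the case $\tr\rho^2\le35/36$. We write $f(z)=z\ln z$, with $f(0)=0$.

\subsection{The Gaussian model}

Let $G=(g_1,g_2,\dots)$ be a vector of independent standard Gaussians, and set
\[
h(\rho)=\EE f(G^T\rho G),\qquad h=\EE f(g_1^2),\qquad h'=\EE f\Big(\frac{71g_1^2+g_2^2}{72}\Big).
\]

\begin{lemma}\label{lem:gauss}
We have $0\le h'<h\le\ln3$. Every density matrix satisfies $h(\rho)\le h$, with equality if $\rho$ has rank one. If $\tr\rho^2\le35/36$ then $h(\rho)\le h'$.
\end{lemma}

\begin{proof}
The strict convexity of $f$ gives $0\le h'<h$. Jensen's inequality for the probability measure with density $g_1^2$ gives $h\le\ln\EE g_1^4=\ln3$.

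If $\lambda$ is the vector of eigenvalues of $\rho$, then $h(\rho)=\EE f(\sum_i\lambda_ig_i^2)$. This is a convex symmetric function of $\lambda$, equal to $h$ at the vertices of the simplex. If $\tr\rho^2\le35/36$ then $\max_i\lambda_i\le71/72$. In that case $\lambda$ is majorized by $(71/72,1/72,0,\dots,0)$, so it is a convex combination of permutations of this vector.
\end{proof}

We fix for the rest of the paper the absolute constants
\[
\sigma=\min\Big(\frac{h-h'}{16},\frac1{200}\Big),\qquad\theta=\frac{\sigma}{10}.
\]

\subsection{A finite model}

Let $A$ be an $L\times D$ matrix with rows $a_1,\dots,a_L$ and with $A^TA=I$. For a $D\times D$ density matrix $\rho$, consider the random variable
\[
Z_\rho=L\,a_\omega^T\rho\,a_\omega,\qquad\omega\text{ uniform in }\{1,\dots,L\}.
\]
It is nonnegative and has mean $1$.

\begin{proposition}\label{prop:design}
Given $D\ge2$, one can construct in time $D^{O(1)}$ a rational matrix $A$ as above, with $L=D^{O(1)}$ a power of $4$, such that
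\[
|\EE\varphi(Z_\rho)-\EE\varphi(G^T\rho G)|\le\sigma
\]
for every density matrix $\rho$ and for each of the functions $\varphi(z)=f(z),\ z^2,\ z^3$.
\end{proposition}

The proof uses bounded independence and is given in the appendix.

\begin{corollary}\label{cor:moments}
For the matrix $A$ of Proposition~\ref{prop:design}:
\begin{itemize}
\item[(i)] $\EE Z_\rho^{1+\theta}\le e^{\theta(h+2\sigma)}$ for every $\rho$;
\item[(ii)] $\EE Z_\rho^{1+\theta}\le e^{\theta(h-14\sigma)}$ if $\tr\rho^2\le35/36$;
\item[(iii)] $\EE Z_\rho^{1-\theta}\le e^{-\theta(h-2\sigma)}$ if $\rho$ has rank one.
\end{itemize}
\end{corollary}

\begin{proof}
For $|u|\le1/2$ and $z>0$, Taylor's formula in $u$ gives
\[
z^{1+u}\le z+uf(z)+\frac{u^2}{2}\,z(\ln z)^2e^{|\ln z|/2}\le z+uf(z)+\frac{u^2}2(3+z^3).
\]
By convexity $\EE(G^T\rho G)^3\le\EE g_1^6=15$, so $\EE Z_\rho^3\le16$. Hence
\[
\EE Z_\rho^{1+u}\le\exp\big(u\,\EE f(Z_\rho)+10u^2\big).
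\]
Take $u=\pm\theta$, note that $10\theta^2=\theta\sigma$ and $h'\le h-16\sigma$, and apply Lemma~\ref{lem:gauss}.
\end{proof}

\section{Satisfiability Problems}\label{sec:sat}

Our assumption has a parameter $\gamma\in(1/2,1)$.

\begin{hypothesis}\label{hyp}
No algorithm decides the satisfiability of 3-CNF formulas with $m$ clauses in time $2^{O(m^\gamma)}$.
\end{hypothesis}

The Satisfiability Hypothesis of Stearns and Hunt~\cite{SH90} is equivalent to Hypothesis~\ref{hyp} for all $\gamma<1$~\cite{MIT26}. It is also known as Almost-ETH or Weak ETH. The recently announced refutations of the Exponential Time Hypothesis give running times whose exponent is $n^{1-o(1)}$ on $n$ variables, and are consistent with it; see~\cite{MIT26}.

We start from the nearly linear PCP theorem.

\begin{theorem}[Dinur~\cite{Dinur07}]\label{thm:pcp}
There are a constant $\eta\in(0,1)$ and a polynomial-time algorithm which maps a 3-CNF formula with $m$ clauses to a 3-CNF formula $F$ with $\ell\le m(\log m)^{O(1)}$ clauses, with the following property. If the input is satisfiable, so is $F$. Otherwise every assignment violates at least $\eta\ell$ clauses of $F$.
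\end{theorem}

In the second case we say that $F$ is \emph{far from satisfiable}. By repeating all clauses equally often we may assume that $\ell\ge m$.

As in~\cite{FGLSS96}, a \emph{label} is a clause of $F$ together with an assignment to its variables that satisfies it. Each clause has between $1$ and $7$ labels, so the set $\Lambda$ of labels has size between $\ell$ and $7\ell$. Two labels \emph{conflict} if they give different values to some variable. In particular, distinct labels of one clause conflict.

For $y\in\RR^\Lambda$, let $Sy\in\RR^\ell$ be the vector of the sums of $y$ over the labels of each clause. Let $Y$ be the subspace of those $y$ for which all coordinates of $Sy$ are equal.

\begin{lemma}\label{lem:conflict}
Assume that $F$ is far from satisfiable. If $y\in Y$ is a unit vector and no two labels of $I\subseteq\Lambda$ conflict, then $\sum_{i\notin I}y_i^2\ge\eta/29$.
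\end{lemma}

\begin{proof}
Let $\mu$ be this sum, let $y'$ be the restriction of $y$ to $I$, and write $Sy=\tau\mathbf 1$. Since $\norm S\le\sqrt7$, we have $\norm{Sy'-\tau\mathbf1}\le\sqrt{7\mu}$. The labels of $I$ extend to a single assignment, so at least $\eta\ell$ clauses have no label in $I$. The vector $Sy'$ vanishes on these clauses, and therefore $|\tau|\sqrt{\eta\ell}\le\sqrt{7\mu}$. As $I$ has at most one label per clause,
\[
\sqrt{1-\mu}=\norm{Sy'}\le|\tau|\sqrt\ell+\sqrt{7\mu}\le2\sqrt{7\mu/\eta}.
\]
It follows that $\mu\ge\eta/(28+\eta)$.
\end{proof}

\section{A Subspace of Symmetric Tensors}\label{sec:tensors}

Let $V_w$ be the space of functions $\psi:\Lambda^w\to\RR$ such that:
\begin{itemize}
\item[(a)] $\psi$ is invariant under permutations of its $w$ arguments;
\item[(b)] as a function of any one argument, the others being fixed, $\psi$ belongs to $Y$;
\item[(c)] $\psi(i_1,\dots,i_w)=0$ whenever two of the labels $i_1,\dots,i_w$ conflict.
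\end{itemize}
A satisfying assignment selects one label in each clause. If $y$ is the normalized indicator vector of these labels, then $y^{\otimes w}\in V_w$.

For $\phi:\Lambda^s\to\RR$ with $s\le w$, the \emph{contraction} $\phi\cdot\psi$ is the function $T\mapsto\sum_{T'\in\Lambda^s}\phi(T')\psi(T',T)$. The three conditions are linear and are inherited by each $\psi(T',\cdot)$, so
\begin{equation}\label{eq:closure}
\psi\in V_w\quad\Longrightarrow\quad\phi\cdot\psi\in V_{w-s}.
\end{equation}
Let $\psi$ be a unit vector and let $B\subseteq[w]=\{1,\dots,w\}$. Arrange $\psi$ as a matrix $M$ whose rows are indexed by the arguments in $B$ and whose columns are indexed by the other arguments. The \emph{marginal} of $\psi$ on $B$ is the density matrix $\rho_B=MM^T$. Note that $\phi^T\rho_{[s]}\phi=\norm{\phi\cdot\psi}^2$.

For $\psi=y^{\otimes w}$ all marginals have rank one. In the rest of this section $F$ is far from satisfiable, and we show that this forces the marginals away from rank one.

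\subsection{One position}

Set $c_1=\eta^2/10^6$.

\begin{proposition}\label{prop:depletion}
Let $2\le w\le\ell$ and let $\psi\in V_w$ be a unit vector. The largest eigenvalue of $\rho_{\{1\}}$ is at most $1-c_1w/\ell$.
\end{proposition}

\begin{proof}
Write this eigenvalue as $1-\epsilon$. We may assume that $\epsilon\le\eta/2000$, since otherwise there is nothing to prove. Let $y$ be a corresponding unit eigenvector. It is a combination of columns of $M$, so $y\in Y$ by (b). With $\chi=y\cdot\psi$ we have
\begin{equation}\label{eq:first}
\psi=y\otimes\chi+r,\qquad\norm\chi^2=1-\epsilon,\qquad\norm r^2=\epsilon .
\end{equation}
Now contract the \emph{second} argument of~\eqref{eq:first} with $y$. By symmetry the left-hand side becomes $\chi$. With $\chi'=y\cdot\chi$ we obtain
\begin{equation}\label{eq:second}
\chi=y\otimes\chi'+r',\qquad\norm{r'}^2\le\epsilon .
\end{equation}
This decomposition is orthogonal, so $\norm{\chi'}^2\ge1-2\epsilon$.

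Call a label $j$ \emph{heavy} if
\[
y_j^2\ge\frac{\eta}{1000\,\ell}\qquad\text{and}\qquad\norm{r'(j,\cdot)}\le\frac{|y_j|}4 .
\]
The sum of $y_j^2$ over the other labels is at most $7\eta/1000+16\epsilon\le0.015\,\eta$. Let $q_j$ be the sum of $\chi(T)^2$ over the tuples $T\in\Lambda^{w-1}$ that contain $j$. We claim that
\begin{equation}\label{eq:q}
q_j\ge\frac{\eta w}{8000\,\ell}\qquad\text{for every heavy }j.
\end{equation}
This is clear if $q_j>1/16$, so assume that $q_j\le1/16$. Restrict~\eqref{eq:second} to the tuples $(i,T')$ in which $T'$ contains $j$. This shows that the part of $\chi'$ on tuples containing $j$ has norm at most $\sqrt{q_j}+\sqrt\epsilon\le1/2$. The part of $\chi'$ on tuples avoiding $j$ therefore has norm at least $(1-2\epsilon-1/4)^{1/2}\ge3/4$.

Next, restrict~\eqref{eq:second} to the tuples $(j,T')$ in which $T'$ avoids $j$. On these tuples $\chi$ has norm at least $3|y_j|/4-|y_j|/4=|y_j|/2$. Since $\chi$ is symmetric, the same bound holds for each of the $w-1$ possible positions of a unique occurrence of $j$. These sets of tuples are disjoint. Hence $q_j\ge(w-1)y_j^2/4$, which gives~\eqref{eq:q}.

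Let $I$ be the set of heavy labels that conflict with no heavy label, and let $J$ be the set of the other heavy labels. By Lemma~\ref{lem:conflict},
\[
\sum_{i\in J}y_i^2\ge\frac{\eta}{29}-0.015\,\eta\ge\frac{\eta}{60}.
\]
Each $i\in J$ conflicts with some heavy $j$. By (c) and~\eqref{eq:first}, we have $r(i,T)=-y_i\chi(T)$ for every $T$ containing $j$. Thus $\norm{r(i,\cdot)}^2\ge y_i^2q_j$. Summing over $J$ and using~\eqref{eq:q}, we conclude that
\[
\epsilon\ge\frac\eta{60}\cdot\frac{\eta w}{8000\,\ell}\ge\frac{c_1w}{\ell}.\qedhere
\]
\end{proof}

\subsection{A block of positions}

For a block of about $\ell/w$ positions, the loss in Proposition~\ref{prop:depletion} accumulates to a constant.

\begin{proposition}\label{prop:block}
Let $s$ be odd, with $2s\le w\le\ell$ and $c_1s(w-s)\ge\ell$. Every unit vector $\psi\in V_w$ satisfies $\tr\rho_{[s]}^2\le35/36$.
\end{proposition}

\begin{proof}
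Let $E_B$ be the orthogonal operator which exchanges the arguments in $B$ between the two factors of $\Psi=\psi\otimes\psi$. Then $\langle\Psi,E_B\Psi\rangle=\tr\rho_B^2$. The operators $\Pi_i=(I+E_{\{i\}})/2$ are commuting orthogonal projections. Define
\[
p_j(\psi)=\norm{\Pi_1\cdots\Pi_j\Psi}^2=2^{-j}\sum_{B\subseteq[j]}\tr\rho_B^2 .
\]
Set $\alpha=c_1(w-s)/\ell\ge1/s$. We first show by induction on $j=0,\dots,s$ that
\begin{equation}\label{eq:pj}
p_j(\psi)\le\frac{1+(1-\alpha)^j}2\qquad\text{for every unit vector }\psi\in V_{w-s+j}.
\end{equation}
The case $j=0$ is trivial. For $j\ge1$, take a singular value decomposition $\psi=\sum_a\sqrt{\lambda_a}\,e_a\otimes\psi_a$ with respect to the first argument, with all $\lambda_a>0$. The $\psi_a$ are orthonormal and lie in $V_{w-s+j-1}$ by~\eqref{eq:closure}. After grouping the two first arguments, $\Pi_1\Psi$ is equal to
\[
\sum_a\lambda_a(e_a\otimes e_a)\otimes(\psi_a\otimes\psi_a)
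+\sum_{a<b}\sqrt{\lambda_a\lambda_b}\;\frac{e_a\otimes e_b+e_b\otimes e_a}{\sqrt2}\otimes\frac{\psi_a\otimes\psi_b+\psi_b\otimes\psi_a}{\sqrt2}.
\]
These terms remain orthogonal when $\Pi_2\cdots\Pi_j$ is applied. With $u=\sum_a\lambda_a^2$, the induction hypothesis gives
\[
p_j(\psi)\le\sum_a\lambda_a^2\,p_{j-1}(\psi_a)+\frac{1-u}2\le\frac{1+u(1-\alpha)^{j-1}}2 .
\]
Proposition~\ref{prop:depletion} gives $u\le\max_a\lambda_a\le1-\alpha$, which proves~\eqref{eq:pj}. In particular $p_s(\psi)\le(1+1/e)/2<3/4$ for $\psi\in V_w$.

It remains to pass from the average over $B$ to the set $[s]$. Let $d(B)=\norm{E_B\Psi-\Psi}$, so that $d(B)^2=2(1-\tr\rho_B^2)$. By symmetry $d(B)$ depends only on $|B|$. Moreover $d(B\triangle B')\le d(B)+d(B')$, because $E_{B\triangle B'}=E_BE_{B'}$.

Since $w\ge2s$, a set $B\subseteq[s]$ of even size is the symmetric difference of two subsets of $[w]$ of size $s$. Hence $d(B)\le2d([s])$. If $B\subseteq[s]$ has odd size then $[s]\setminus B$ has even size, and $d(B)\le3d([s])$. Therefore
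\[
\frac14<1-p_s(\psi)=2^{-s}\sum_{B\subseteq[s]}\frac{d(B)^2}2\le9\,(1-\tr\rho_{[s]}^2).\qedhere
\]
\end{proof}

\section{Satisfiability and the Restricted Isometry Property}\label{sec:square}

The reduction takes as input a formula $F$ with $\ell$ clauses and an even integer $t$ such that
\[
2/c\le t\le c_1\ell/8,\qquad\text{where }c=\theta\sigma/2 .
\]
It uses a fixed rational constant $a$ with $e^{-(h-3\sigma)}\le a\le e^{-(h-3.5\sigma)}$.
\begin{enumerate}
\item Let $s$ be the least odd integer with $c_1s^2t\ge2\ell$, and set $w=st$.
\item Construct the $L\times D$ matrix $A$ of Proposition~\ref{prop:design} for $D=|\Lambda|^s$, and set $N=L^t$.
\item View $V_w$ as a subspace of $(\RR^D)^{\otimes t}$ by cutting the arguments into $t$ blocks of length $s$. Let $P$ be the orthogonal projection of $\RR^N$ onto $U=A^{\otimes t}V_w$.
\item Output $\Phi=I-P$ and $k=\lfloor Na^t\rfloor$.
\end{enumerate}
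Set $R=e^{ct}$. We have $w\le\sqrt{2\ell t/c_1}+2t\le\ell$. Since $D\le L\le D^{O(1)}$ and $1/3\le a\le e^{-12\sigma}$, we also have
\begin{equation}\label{eq:size}
t\log\ell\le\log N=O(\sqrt{\ell t}\,\log\ell),\qquad\frac{N}{2\cdot3^t}\le k\le\frac N{R^5}.
\end{equation}
The space $V_w$ is defined by $N^{O(1)}$ linear equations with coefficients $0,\pm1$ in $D^t\le N$ unknowns. So $\Phi$ is rational, and Gaussian elimination computes it exactly in time $N^{O(1)}$.

\subsection{Analysis of the reduction}

Let $\psi\in V_w$ be a unit vector, and let $v=A^{\otimes t}\psi$, which is again a unit vector. Draw a coordinate $\omega=(\omega_1,\dots,\omega_t)$ with probability $v(\omega)^2$. Starting from $\psi_0=\psi$, let $\psi_j$ be the normalization of $a_{\omega_j}\cdot\psi_{j-1}$. By~\eqref{eq:closure} it is a unit vector of $V_{(t-j)s}$.

Let $\rho_j$ be the marginal of $\psi_{j-1}$ on its first $s$ arguments. It is determined by $\omega_1,\dots,\omega_{j-1}$. Because $A^TA=I$, the conditional probability of $\omega_j$ given these earlier indices is $a_{\omega_j}^T\rho_ja_{\omega_j}$. Writing $X_j=L\,a_{\omega_j}^T\rho_ja_{\omega_j}$, we thus have, for $u>-1$,
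\begin{equation}\label{eq:chain}
Nv(\omega)^2=X_1\cdots X_t,\qquad\EE[X_j^u\mid\omega_1,\dots,\omega_{j-1}]=\EE Z_{\rho_j}^{1+u}.
\end{equation}
In the last expectation $\rho_j$ is held fixed and the row of $A$ is uniform, as in Section~\ref{sec:forms}.

\begin{lemma}\label{lem:bad}
If $F$ is satisfiable then $(\Phi,k)$ is $R$-bad.
\end{lemma}

\begin{proof}
Take $\psi=y^{\otimes w}$ for a satisfying assignment. Every $\rho_j$ has rank one. By~\eqref{eq:chain} and Corollary~\ref{cor:moments}(iii),
\[
\EE\,(Nv(\omega)^2)^{-\theta}\le e^{-\theta(h-2\sigma)t}.
\]
Let $T$ be the set of coordinates where $Nv(\omega)^2>e^{(h-3\sigma)t}$. Since $v$ is a unit vector, $|T|\le Ne^{-(h-3\sigma)t}$, and so $|T|\le k$. By Markov's inequality, $\Pr[\omega\notin T]\le e^{-\theta\sigma t}=R^{-2}$.

Let $x$ be the restriction of $v$ to $T$. Then $\norm x^2\ge1-R^{-2}$. As $\Phi$ is an orthogonal projection and $\Phi v=0$,
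\[
\norm{\Phi x}^2=\norm{\Phi(x-v)}^2\le R^{-2}\le\norm x^2/R.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:good}
If $F$ is far from satisfiable then $(\Phi,k)$ is $R$-good.
\end{lemma}

\begin{proof}
Let $v$ be any unit vector of $U$. For $j\le t/2$, the tensor $\psi_{j-1}$ has $w'=(t-j+1)s$ arguments, where $2s\le w'\le\ell$ and $c_1s(w'-s)\ge c_1s^2t/2\ge\ell$. Proposition~\ref{prop:block} shows that $\tr\rho_j^2\le35/36$, whatever the earlier indices are. We apply Corollary~\ref{cor:moments}(ii) to these $t/2$ steps and Corollary~\ref{cor:moments}(i) to the others. By~\eqref{eq:chain},
\[
\EE\,(Nv(\omega)^2)^\theta\le e^{\theta(h-6\sigma)t}.
\]
By Markov's inequality, the coordinates where $Nv(\omega)^2>e^{(h-5\sigma)t}$ carry mass at most $e^{-\theta\sigma t}=R^{-2}$. A set $T$ of at most $Rk$ coordinates has size at most $Ne^{-(h-4\sigma)t}$, because $c\le\sigma/2$. Hence
\[
\sum_{\omega\in T}v(\omega)^2\le R^{-2}+\frac{|T|}Ne^{(h-5\sigma)t}\le R^{-2}+e^{-\sigma t}\le\frac1R .
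\]
Now let $x$ be supported on such a set $T$. If $Px\ne0$, apply this bound to $v=Px/\norm{Px}$. Cauchy--Schwarz gives $\norm{Px}^2=\langle v,x\rangle^2\le\norm x^2/R$. In all cases, therefore, $\norm{\Phi x}^2=\norm x^2-\norm{Px}^2$ lies between $(1-1/R)\norm x^2$ and $\norm x^2$.
\end{proof}

\subsection{Hardness from Hypothesis~\ref{hyp}}

\begin{theorem}\label{thm:main}
Assume Hypothesis~\ref{hyp} for some $\gamma\in(1/2,1)$. The following hold for $N\times N$ matrices, even if these are required to be orthogonal projections.
\begin{itemize}
\item[(i)] For every $0<\beta<2-1/\gamma$, no polynomial-time algorithm solves the $R$-gap problem with $R=2^{(\log N)^\beta}$.
\item[(ii)] For every constant $R\ge3$ there is $\alpha>0$ such that the $R$-gap problem with $k\ge\alpha N$ has no algorithm running in time $2^{O((\log S)^{1+\beta})}$ on inputs of length $S$, for any $0\le\beta<2\gamma-1$.
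\end{itemize}
Under the Satisfiability Hypothesis, both statements hold for every $\beta\in(0,1)$.
\end{theorem}

\begin{proof}
Given a formula with $m$ clauses, where $m$ is large, apply Theorem~\ref{thm:pcp} and then the reduction. By Lemmas~\ref{lem:bad} and~\ref{lem:good}, an algorithm for the gap problem with any gap between $3$ and $e^{ct}$ decides the formula.

For (i), the quantity $2\tau/(1+\tau)$ tends to $2-1/\gamma$ as $\tau\to2\gamma-1$. So we can fix a rational $\tau\in(0,2\gamma-1)$ with $\beta(1+\tau)/2<\tau$. Take $t=2\lceil m^\tau\rceil$. By~\eqref{eq:size}, $\log N\le m^{(1+\tau)/2+o(1)}$, and thus $e^{ct}\ge2^{(\log N)^\beta}$ for large $m$. A polynomial-time algorithm would decide the formula in time $N^{O(1)}=2^{O(m^\gamma)}$.

For (ii), take a constant $t$ with $e^{ct}\ge R$, and set $\alpha=3^{-t}/2$. Now $\log S=O(\log N)\le m^{1/2+o(1)}$. The total time would be at most $2^{m^{(1+\beta)/2+o(1)}}$, which is again $2^{O(m^\gamma)}$.
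\end{proof}

The same instances are hard for the norm $\norm P_{2\to4}=\max_{\norm x=1}\norm{Px}_4$.

\begin{corollary}\label{cor:24}
Under Hypothesis~\ref{hyp}, for every $0<\beta<2-1/\gamma$, no polynomial-time algorithm approximates the $2\to4$ norm of $N\times N$ matrices within a factor $2^{(\log N)^\beta}$.
\end{corollary}

\begin{proof}
The norm $\norm P_{2\to4}$ is the maximum of $\norm v_4$ over the unit vectors $v\in U$. By~\eqref{eq:chain}, $N\norm v_4^4=\EE[X_1\cdots X_t]$. By Proposition~\ref{prop:design}, the conditional mean of $X_j$ is within $\sigma\le1/200$ of $\EE(G^T\rho_jG)^2=1+2\tr\rho_j^2$. If $F$ is satisfiable, this gives
\[
N\norm P_{2\to4}^4\ge(3-\sigma)^t\ge8.97^{t/2}.
\]
If $F$ is far from satisfiable, it gives
\[
N\norm P_{2\to4}^4\le\big((3+\sigma)(3-1/18+\sigma)\big)^{t/2}\le8.87^{t/2}.
\]
The gap is $e^{\Omega(t)}$, and we choose $t$ as in Theorem~\ref{thm:main}(i).
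\end{proof}

\section{Hardness for Rectangular Matrices}\label{sec:rect}

Sensing matrices have fewer rows than columns. To reach this shape we use the padding of Koiran and Zouzias~\cite{KZ11}, which replaces $\Phi$ by
\[
\Phi'=\begin{pmatrix}\Phi&0\\0&B\end{pmatrix}.
\]
If $(\Phi,k)$ is $R$-bad then so is $(\Phi',k)$. If $\Phi$ and $B$ both satisfy the $(Rk,1/R)$-RIP then so does $\Phi'$, since squared norms add over the two blocks. We need two standard choices for $B$.
\begin{itemize}
\item For a prime power $p$ and $r<p$, there is an explicit $p^2\times p^{r+1}$ matrix with entries $0$ and $1/\sqrt p$ which satisfies the $(K,Kr/p)$-RIP for all $K<p/r$~\cite{DeVore07}.
\item An $N\times M$ matrix with independent uniform entries $\pm1/\sqrt N$ satisfies the $(K,\delta)$-RIP with probability at least $1-2e^{-c'\delta^2N}$, provided that $N\ge C'\delta^{-2}K\log(eM/K)$. Here $c'$ and $C'$ are absolute constants~\cite{Vershynin}.
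\end{itemize}

\begin{theorem}\label{thm:rect}
Fix an integer $b\ge2$. Under Hypothesis~\ref{hyp}, the gap problem of Theorem~\ref{thm:main}(i) remains hard for matrices with $n$ rows and at least $n^b$ columns.

If Hypothesis~\ref{hyp} also holds for bounded-error randomized algorithms, then this problem is hard for $n\times n^b$ matrices with $k\ge n^{1-o(1)}$. The gap problem of Theorem~\ref{thm:main}(ii) is then hard for $n\times bn$ matrices with $k=\Omega(n)$.
\end{theorem}

\begin{proof}
Let $\Phi$, $N$, $k$ and $R=e^{ct}$ come from the reduction. Recall that $N$ is a power of $4$ and that $R^5\le N$. In each case below the padded matrix is rational and has $N^{O(1)}$ entries. The choice of $t$ in the proof of Theorem~\ref{thm:main} is therefore unaffected.

For the first claim, take the explicit matrix with $p=N^2$ and $r=2b$. For large $N$ its parameter at order $Rk\le N$ is at most $2b/N\le1/R$. The padded matrix has at most $2N^4$ rows and at least $N^{4b+2}\ge(2N^4)^b$ columns.

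For the other claims, take the random matrix with $M=(2N)^b-N$ or $M=(2b-1)N$, respectively, so that $n=2N$. Since $Rk\le N/R^4$, the condition for the $(Rk,1/R)$-RIP follows from
\[
C'\log(eR^4M/N)\le R^2 .
\]
In the first case this holds for large $m$, because $R=2^{m^{\Omega(1)}}$ while the logarithm is polynomial in $m$. In the second case it holds when $t$ is a large enough constant. The failure probability tends to $0$, as $N/R^2\ge\sqrt N$. Finally, \eqref{eq:size} gives $k\ge N^{1-O(1/\log\ell)}$, and $k=\Omega(N)$ when $t$ is constant.
\end{proof}

\section{Hardness of the Lower Inequality}\label{sec:lower}

The lower inequality of the RIP is the one that keeps distinct sparse signals apart. Taken alone, it is meaningful only for normalized columns, since otherwise one could simply scale up the matrix. We show that it is then at least as hard to certify as the distortion of a subspace. The relation between distortion and sparse recovery goes back to Kashin and Temlyakov~\cite{KT07}.

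For a nonzero subspace $V\subseteq\RR^q$, set
\[
\nu(V)=\min_{v\in V\setminus\{0\}}\frac{\norm v_1^2}{\norm v^2}\in[1,q].
\]

\begin{theorem}[Bhattiprolu~\cite{Bha26}]\label{thm:bha}
Assume that $\mathsf{NP}\not\subseteq\mathsf{BPTIME}(2^{(\log n)^{O(1)}})$. For every $\epsilon>0$, no polynomial-time algorithm approximates the distortion $\sqrt{q/\nu(V)}$ of a given subspace $V\subseteq\RR^q$ within a factor $2^{(\log q)^{1-\epsilon}}$.
\end{theorem}

Let $R\ge3$ and $\kappa\ge1$ be integers, and let $P$ be the orthogonal projection onto $V$. We replace each coordinate by a group of $M=(2qR)^2$ coordinates, and set $N=qM$. Define $B:\RR^N\to\RR^q$ by $(Bx)_i=M^{-1/2}\sum_{j=1}^Mx_{ij}$, so that $BB^T=I$. Put
\[
\Phi=(I-B^TB)+2q\,B^T(I-P)B,\qquad k=2MR\kappa .
\]
The two terms of $\Phi$ have orthogonal ranges, and therefore
\begin{equation}\label{eq:cloud}
\norm{\Phi x}^2=\norm x^2-\norm{Bx}^2+4q^2\norm{(I-P)Bx}^2 .
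\end{equation}
In particular, every column of $\Phi$ has squared norm between $1-1/M$ and $1+1/R^2$.

\begin{lemma}\label{lem:cloud}
If $\nu(V)\le\kappa$ then $(\Phi,k)$ is $R$-bad. If $\nu(V)\ge4R^3\kappa$ then $\norm{\Phi x}^2\ge(1-1/R)\norm x^2$ for every $Rk$-sparse $x$.
\end{lemma}

\begin{proof}
Suppose that $v\in V$ is a unit vector with $\norm v_1\le\sqrt\kappa$. Let $m_i=\min(M,\lceil MR\sqrt\kappa\,|v_i|\rceil)$. Define $x$ by placing the value $v_i\sqrt M/m_i$ on $m_i$ coordinates of group $i$, and $0$ elsewhere. Then $Bx=v$, and $x$ has at most $MR\kappa+q\le k$ nonzero coordinates.

Group $i$ contributes $v_i^2$ to $\norm x^2$ if $m_i=M$, and at most $|v_i|/(R\sqrt\kappa)$ otherwise. Hence $1\le\norm x^2\le1+1/R$. By~\eqref{eq:cloud}, $\norm{\Phi x}^2=\norm x^2-1\le\norm x^2/R$.

Suppose now that $\nu(V)\ge4R^3\kappa$, and let $x$ be $Rk$-sparse. Then $\norm{Bx}_1^2\le\norm x_1^2/M\le2R^2\kappa\norm x^2$. Write $Bx=v+e$ with $v=PBx$. We have
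\[
\norm v^2\le\frac{\norm v_1^2}{\nu(V)}\le\frac{2\norm{Bx}_1^2+2q\norm e^2}{\nu(V)}\le\frac{\norm x^2}R+2q\norm e^2 .
\]
Thus $\norm{Bx}^2\le\norm x^2/R+(2q+1)\norm e^2$, and~\eqref{eq:cloud} completes the proof.
\end{proof}

\begin{theorem}\label{thm:lower}
Assume that $\mathsf{NP}\not\subseteq\mathsf{BPTIME}(2^{(\log n)^{O(1)}})$. Fix $\epsilon\in(0,1)$ and let $R=2^{(\log N)^{1-\epsilon}}$. Consider $N\times N$ matrices whose columns all have squared norm in $[1-1/R,1+1/R]$. No polynomial-time algorithm distinguishes $R$-bad pairs $(\Phi,k)$ from pairs such that $\norm{\Phi x}^2\ge(1-1/R)\norm x^2$ for all $Rk$-sparse $x$.
\end{theorem}

\begin{proof}
Given $V\subseteq\RR^q$, use the construction with an integer $R'=2^{\Theta((\log q)^{1-\epsilon/2})}$ in place of $R$. For large $q$ we have $N\le q^4$ and $R'\ge R$. Run the supposed algorithm for $\kappa=1,\dots,q$, and let $\kappa^*$ be the first value for which it answers ``bad''. By Lemma~\ref{lem:cloud} this value exists, and $\kappa^*/2\le\nu(V)<4R'^3\kappa^*$. We have approximated the distortion within a factor $(8R'^3)^{1/2}\le2^{(\log q)^{1-\epsilon/4}}$, contrary to Theorem~\ref{thm:bha}.
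\end{proof}

The matrices of this section need not satisfy the upper inequality at order $Rk$, so Theorem~\ref{thm:lower} does not replace Theorem~\ref{thm:main}. Table~\ref{tab} lists the results.

\begin{table}[ht]
\centering\small
\begin{tabular}{|c|c|c|c|c|}
\hline
Order $k$ & Gap $R$ & Result & Assumption & Dimensions\\
\hline\hline
$n^{1-o(1)}$ & $2^{(\log n)^{1-\epsilon}}$ & Theorem~\ref{thm:main}(i) & SH & $n\times n$\\
$\Theta(n)$ & any constant & Theorem~\ref{thm:main}(ii) & Hypothesis~\ref{hyp}, any $\gamma>1/2$ & $n\times n$\\
$n^{1-o(1)}$ & $2^{(\log n)^{1-\epsilon}}$ & Theorem~\ref{thm:rect} & randomized SH & $n\times n^b$\\
$\Theta(n)$ & any constant & Theorem~\ref{thm:rect} & randomized Hypothesis~\ref{hyp} & $n\times bn$\\
\hline
part of the input & $2^{(\log n)^{1-\epsilon}}$ & Theorem~\ref{thm:lower} & $\mathsf{NP}\not\subseteq\mathsf{BPTIME}(2^{(\log n)^{O(1)}})$ & $n\times n$\\
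\hline
\end{tabular}
\caption{Gap problems with no polynomial-time algorithm. SH is the Satisfiability Hypothesis. The last row concerns only the lower inequality, for normalized columns.}
\label{tab}
\end{table}

\section*{Appendix}

\paragraph{Proof of Proposition~\ref{prop:design}.}
Let $b$ be a power of $4$. It will be an absolute constant. We use the standard construction of $2b$-wise independent uniform signs $\xi_{il}$, for $i\le D$ and $l\le b$. Take a uniform polynomial of degree less than $2b$ over the field with $2^e$ elements, where $Db\le2^e<2Db$. Evaluate it at $Db$ distinct points, and apply a nontrivial additive character. The sample space has size $L=4^{be}\le(2Db)^{2b}$. For a sample point $\omega$, define the row $a_\omega$ by
\[
(a_\omega)_i=\frac1{\sqrt{Lb}}\sum_{l=1}^b\xi_{il}(\omega).
\]
These entries are rational, and pairwise independence gives $A^TA=I$.

We first compare integer moments. For $p=(i,l)$, let $u_p$ be the $i$th column of $\rho^{1/2}$ divided by $\sqrt b$. Then $\sum_p\norm{u_p}^2=1$ and $\norm{u_p}^2\le1/b$. We have $Z_\rho=\|\sum_p\xi_pu_p\|^2$, while $G^T\rho G$ has the law of $\|\sum_pg_pu_p\|^2$. Fix $j\le b$. In computing $\EE Z_\rho^j$ we may treat the signs as fully independent. Following Lindeberg, we replace them by Gaussians one at a time.

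At the step for $p$, let $W$ be the sum of all the other terms. The even moments of each coordinate of $W$ are at most those of a Gaussian with the same variance. Minkowski's inequality then gives $\EE\norm W^{2j}\le(2j-1)!!$. The coefficient of $z^r$ in the polynomial $\norm{W+zu_p}^{2j}$ has absolute value at most $\binom{2j}r\norm W^{2j-r}\norm{u_p}^r$. A sign and a Gaussian have the same first three moments, so only the terms with $r\ge4$ matter. The step therefore changes the expectation by at most $C_j\norm{u_p}^4$, where $C_j$ depends only on $j$. Summing over $p$, we get
\begin{equation}\label{eq:lind}
|\EE Z_\rho^j-\EE(G^T\rho G)^j|\le C_j/b
\end{equation}
uniformly in $D$ and $\rho$. This settles the functions $z^2$ and $z^3$ for large $b$.

Suppose that the bound for $f$ failed for arbitrarily large $b$, say at density matrices $\rho_b$ of arbitrary dimensions. The $j$th moment of $G^T\rho_bG$ is at most $(2j-1)!!\le2^jj!$. Pass to a subsequence along which all these moments converge. The limits obey the same bounds, so they are the moments of a unique law. By~\eqref{eq:lind}, the moments of $Z_{\rho_b}$ have the same limits. By the method of moments, both sequences converge in distribution to this law.

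Since $|f(z)|\le1+z^2$ and the third moments are bounded, the variables $f(Z_{\rho_b})$ and $f(G^T\rho_bG)$ are uniformly integrable. Their expectations thus have the same limit, a contradiction. Every sufficiently large constant $b$ therefore works for all $D$ and $\rho$. For such a fixed $b$, the construction takes time $D^{O(1)}$.\qed

\end{document}
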